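\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Mod}{Mod}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Sharp bounds on the number of non-simple geodesics on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the order of magnitude of the number of closed geodesics with length at most $L$ and at most $K$ self-intersections on a compact hyperbolic surface of genus $g$ with $n$ boundary components. Up to bounded factors it is
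$L^{6g-6+2n}K^{-(3|\chi|+2)/4}e^{\pi\sqrt{2|\chi|K}}$
once $L\geq C\sqrt K\log K$. On a closed surface this already holds for $L\geq(1+\epsilon)\pi\sqrt{2|\chi|K}$. The main tool is an exact product formula that counts the multicurves carried by a train track according to their self-intersection number.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $\S$ be a compact, connected, oriented surface of genus $g$ with $n\geq0$ boundary components and Euler characteristic $\chi<0$. Fix a hyperbolic metric $X$ on $\S$ with geodesic boundary. Closed geodesics are primitive and unoriented. We write $l(\gamma)$ for length, $i(\cdot,\cdot)$ for the bilinear intersection form, and $i(\gamma)=\frac12 i(\gamma,\gamma)$ for the number of self-intersections. Sapir \cite{Sap15} asked how the size of
\[
\G^c(L,K)=\{\gamma \text{ a closed geodesic} \mid l(\gamma)\leq L,\ i(\gamma)\leq K\}
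\]
grows when $K$ varies with $L$. We give upper and lower bounds that agree up to a constant factor.

Throughout, $c$ and $C$ denote positive constants that depend only on $X$ and on parameters already fixed. We write $\asymp$ for equality up to such factors. We begin with pairs of pants.

\begin{theorem}\label{thm:pants}
On a hyperbolic pair of pants, if $K\geq2$ and $L\geq C\sqrt K\log K$, then
\[
\#\G^c(L,K)\asymp K^{-5/4}e^{\pi\sqrt{2K}}.
\]
\end{theorem}

This is a special case of the result for arbitrary surfaces. Set
\[
d=6g-6+2n,\qquad r=3|\chi|,\qquad \Lambda=\pi\sqrt{2|\chi|K},\qquad Q(K)=K^{-(r+2)/4}e^{\Lambda}.
\]

\begin{theorem}\label{thm:main}
Fix $\epsilon>0$.
\begin{enumerate}
\item For all $L,K\geq1$ we have $\#\G^c(L,K)\leq CL^dQ(K)$.
\item Suppose $\S$ has boundary. If $K\geq2$ and $L\geq C\sqrt K\log K$, then
\[
\#\G^c(L,K)\asymp L^dQ(K).
\]
If $K\geq C$ and $L\geq C\sqrt K$, then $\#\G^c(L,K)\geq e^{(1-\epsilon)\Lambda}$.
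\item Suppose $\S$ is closed. If $K\geq1$ and $L\geq C$, then
\[
\#\G^c(L,K)\asymp
\begin{cases}
e^L/L & \text{for } L\leq\Lambda,\\
L^dQ(K) & \text{for } L\geq(1+\epsilon)\Lambda.
\end{cases}
\]
\end{enumerate}
\end{theorem}

The threshold $\sqrt K\log K$ in (2) cannot be lowered (Remark \ref{rem:range}). In two ranges we know less. On a closed surface with $\Lambda<L<(1+\epsilon)\Lambda$, monotonicity gives the count only to within a factor $CK^{d/4}$. On a surface with boundary we do not find the exponential rate when $L=O(\sqrt K)$.

Behind these bounds is an exact count. A \textbf{multigeodesic} is a finite, possibly empty, sum of closed geodesics with positive integer multiplicities. Let $p_r(k)$ be the number of $r$-colored partitions of $k$, so that
\[
Z(q):=\sum_{k\geq0}p_r(k)q^k=\prod_{j\geq1}(1-q^j)^{-r}.
\]
When $\S$ has boundary, each multigeodesic has a \textbf{shear vector} in a lattice of rank $d$ (Section \ref{sec:shear}).

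\begin{theorem}\label{thm:exact}
Suppose $\S$ has boundary. For each $s$ in this lattice and each $k\geq0$, exactly $p_r(k)$ multigeodesics in the interior of $\S$ have shear vector $s$ and $k$ self-intersections. In particular, the interior of a pair of pants contains exactly $p_3(k)$ multigeodesics with $k$ self-intersections.
\end{theorem}

We also get the growth rate of the number of curve types. Let $\Mod$ be the mapping class group of $\S$, with the boundary not fixed pointwise.

\begin{cor}\label{cor:orbits}
The number of $\Mod$ orbits of closed geodesics with at most $K$ self-intersections is $\exp\big(\pi\sqrt{2|\chi|K}+O(\log K)\big)$.
\end{cor}

\subsection{Previous results}
On a closed surface, the number of closed geodesics of length at most $L$ is asymptotic to $e^L/2L$ \cite{Hub59}. At the other extreme, by \cite{Mir08,Mir16,ES22}, each closed geodesic $\beta_0$ in the interior of $\S$ satisfies
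\begin{equation}\label{eq:orbit}
\#\{\beta\in\Mod\cdot\beta_0\mid l(\beta)\leq L\}\asymp L^d\qquad\text{for } L\geq l(\beta_0),
\end{equation}
with constants that depend on $\beta_0$. This settles the case of bounded $K$, so we assume in all proofs that $K$ is a large integer.

For growing $K$ and $L\geq C\sqrt K$, Sapir \cite{Sap15} proved the lower bound $c(L/\sqrt K)^d2^{\sqrt{K/12}}$. In \cite{Sap16} she proved the upper bound $(CL)^{C\sqrt K}$, which Torkaman \cite{Tor26} improved when $K$ is a small multiple of $L^2$.

Aougab and Souto \cite{AS18} showed that on a closed surface the number of orbits in Corollary \ref{cor:orbits} is exponential in $\sqrt K$, with rate at most $4\sqrt{2|\chi|}$. Their lower bound uses Lalley's theorems on random geodesics. When each double point is counted once, their argument gives the rate $\pi\sqrt{2|\chi|}$.

The closest earlier result is due to Parlier \cite{Par26}. By encoding multicurves with $6|\chi|$ partitions, he proved the upper bound
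\[
(CL)^{12|\chi|}e^{2\pi\sqrt{|\chi|K}}
\]
on surfaces with boundary, and the same bound with $|\chi|+1$ in place of $|\chi|$ on closed surfaces. He asked whether the true coefficient of $\sqrt K$ in the exponent, for $K=\varepsilon L^2$ and $\varepsilon\to0$, is $\pi\sqrt{2|\chi|}$. Theorem \ref{thm:main} and Remark \ref{rem:multi} show that it is. The theorem also gives the exact powers of $L$ and $K$.

\subsection{Idea of proof}
\begin{itemize}
\item In Section \ref{sec:model} we count the multicurves with given weights on a train track. The generating function is a product over the switches. We prove this by splitting the track while allowing branches to cross, so that each splitting becomes the $q$-Vandermonde identity.
\item In Section \ref{sec:connect} we cut a multicurve at one point of the track and reglue it at random. This shows that the chance of getting a single curve is $O(K^{-1/4})$, and tells us when that order is attained.
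\item In Section \ref{sec:boundary} we treat surfaces with boundary, where one track carries every curve.
\item In Section \ref{sec:closed} we treat closed surfaces. For the upper bound we push curves onto a track with a pseudo-Anosov map. For the lower bound we average the construction of \cite{AS18} over Teichm\"uller space.
\end{itemize}

Several ingredients have earlier sources. Reading intersections from common subpaths goes back to \cite{BS84,CL87}. Tracks with crossings, and the comparison of a curve with the simple multicurve of the same weights, appear in \cite{ES16}. For the oriented track with two switches, our formula amounts to the correspondence between words and multisets of necklaces \cite{GR93}, seen through Lorenz braids \cite{BW83}. Revealing a random permutation one step at a time is a standard way to study its cycles; see for example \cite{GP18}.

\section{A combinatorial model for multicurves}\label{sec:model}

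\subsection{Tracks and crossings}
A \textbf{track} is a finite disjoint union of circles and trivalent graphs. Its circles and edges are \textbf{branches}, and its vertices are \textbf{switches}. At each switch one half-branch is the \textbf{trunk}, and the other two are labeled $+$ and $-$. A track need not lie in a surface. When it does, $+$ is on the left as we come out of the trunk.

A \textbf{route} is an immersed path that uses the trunk whenever it passes a switch. Thus a route that enters a switch by the trunk \textbf{turns} $+$ or $-$, and otherwise it has no choice. No finite or closed route equals its own reverse, because it would have to backtrack.

A \textbf{cycle} is a primitive unoriented closed route. A \textbf{multicycle} is a finite sum of cycles with positive integer multiplicities. We count a closed route that runs $j$ times around the cycle $\delta$ as $j\delta$.

A \textbf{weight} $w$ assigns a non-negative integer $w_b$ to each branch $b$, so that at each switch $v$ the weight of the trunk is the sum of the other two weights $w_v^+$ and $w_v^-$. The weight of a multicycle records its number of passages through each branch.

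\begin{defi}
A \textbf{corridor} is an unoriented finite route between switches whose first and last half-branches are trunks. Each passage of a multicycle $\gamma$ through a corridor $P$ has two signs, namely the turns made on leaving $P$ at its two ends. A \textbf{crossing} consists of a corridor, a passage of type $++$ through it, and a passage of type $--$ through it. The number of crossings is
\[
\cro(\gamma)=\sum_P N_{++}(P)N_{--}(P),
\]
where $N_{\sigma\sigma'}(P)$ counts the passages of each type.
\end{defi}

The sum is finite, since two periodic routes that agree for long enough agree forever.

\subsection{Splitting}\label{sec:split}
A branch $e$ is \textbf{large} if it is the trunk at both of its ends $u$ and $v$. To \textbf{split} $e$, remove $e$, $u$ and $v$. Make the four loose half-branches the trunks of new switches $u_\pm$ and $v_\pm$, indexed by their old labels. Then join each $u_\sigma$ to each $v_{\sigma'}$ by a new branch $e_{\sigma\sigma'}$, labeled $\sigma'$ at $u_\sigma$ and $\sigma$ at $v_{\sigma'}$.

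Multicycles on the old track $\tau$ correspond bijectively to multicycles on the new track $\tau'$, and they make the same sequences of turns. Let $a_\pm=w_u^\pm$ and $b_\pm=w_v^\pm$. The weights $x_{\sigma\sigma'}$ of the new branches form a $2\times2$ matrix with row sums $a_\pm$ and column sums $b_\pm$.

\begin{lem}\label{lem:split}
We have $\cro_\tau(\gamma)=\cro_{\tau'}(\gamma)+x_{++}x_{--}$.
\end{lem}

\begin{proof}
There are $x_{++}x_{--}$ crossings with corridor $e$. Take a crossing with corridor $P\neq e$. Wherever $e$ occurs in the interior of $P$, the two passages use the same new branch. If $P$ ends with $e$, then in $\tau'$ they separate one branch earlier, with the same turns. So we get a crossing in $\tau'$. Conversely, a crossing in $\tau'$ gives one in $\tau$ when we add $e$ to each end of its corridor that lies at a new switch. These constructions are inverse to each other.
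\end{proof}

We will use splittings in the following way. Suppose the track has a weight that is positive on every branch. Let $o$ be a point inside a branch $e_0$ that is not a circle, and call the two directions at $o$ west and east. Walk west from $o$, along branches $e_0,\dots,e_h$, until we first enter a switch by its trunk. This must happen, because the weights of the $e_j$ increase strictly.

If $h\geq1$, then $e_h$ is large, and splitting it lowers $h$ by one. Once $h=0$, we can \textbf{slide} $o$ west across the switch onto the half-branch labeled $\sigma$. The passages through the new point are the passages through the old point whose first westward turn is $\sigma$. A split track again has a positive weight, so we can repeat the process. This proves the following.

\begin{lem}\label{lem:word}
Given such a point $o$ and a finite sequence of signs, there is a finite sequence of splittings and a branch $b$ of the resulting track with the following property. For every multicycle, $w_b$ is the number of passages through $o$ whose first westward turns are the given signs.
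\end{lem}

\subsection{Counting multicycles}
Write $(q)_m=\prod_{j=1}^m(1-q^j)$ and $\qb{a+b}{a}=(q)_{a+b}/(q)_a(q)_b$. Let
\[
Z_w(q)=\sum_{\gamma\text{ of weight }w}q^{\cro(\gamma)}.
\]

\begin{theorem}\label{thm:product}
For every track, every weight $w$ and $0\leq q<1$,
\[
Z_w(q)=\prod_{\text{switches }v}\qb{w_v^++w_v^-}{w_v^+}^{1/2}.
\]
\end{theorem}

\begin{proof}
We induct on $D=\sum_v w_v^+w_v^-$. Delete the branches of weight zero and erase the vertices that are no longer trivalent. This changes neither $D$ nor either side of the formula. If no switch remains, there is exactly one multicycle of weight $w$, and it has no crossings.

Otherwise, a heaviest branch $e$ among those that are not circles is large. Split it. For each possible matrix $x$, the quantity $D$ drops by $2(x_{++}x_{--}+x_{+-}x_{-+})$. This is positive because no row or column of $x$ vanishes. The product in the statement gets multiplied by
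\begin{equation}\label{eq:ratio}
\frac{(q)_{a_+}(q)_{a_-}(q)_{b_+}(q)_{b_-}}{(q)_{w_e}\prod_{\sigma,\sigma'}(q)_{x_{\sigma\sigma'}}}
=\qb{a_+}{x_{+-}}\qb{a_-}{x_{--}}\Big/\qb{w_e}{b_-}.
\end{equation}
By Lemma \ref{lem:split} and induction, it is enough to show that these ratios, multiplied by $q^{x_{++}x_{--}}$, add up to $1$. With $k=x_{+-}$, this is the $q$-Vandermonde identity \cite[Chapter 3]{And76}
\[
\sum_k q^{(a_+-k)(b_--k)}\qb{a_+}{k}\qb{a_-}{b_--k}=\qb{a_++a_-}{b_-}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:count}
On a track with $2r$ switches, at most $p_r(k)$ multicycles have weight $w$ and $k$ crossings. If all branches have weight at least $N$, then equality holds for $k\leq N$, and
\begin{equation}\label{eq:trunc}
Z_w(q)\geq Z(q)\prod_{j>N}(1-q^j)^{2r}.
\end{equation}
\end{cor}

\begin{proof}
By Theorem \ref{thm:product}, $Z_w(q)=\prod_j(1-q^j)^{-r_j}$ with $|r_j|\leq r$. The coefficients of $(1-q^j)^{-r_j}$ are bounded in absolute value by those of $(1-q^j)^{-r}$. If all weights are at least $N$, then $r_j=r$ for $j\leq N$.
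\end{proof}

\subsection{Turning geodesics into cycles}\label{sec:tracks}
We now choose a track $\tau_0\subset\S$ with $2r$ switches.

If $\S$ has boundary, take a trivalent spine $G$. It has $r$ edges. Replace each vertex by a cusped triangle made of three \textbf{corner} branches. The edges of $G$ become the large branches of $\tau_0$, and routes correspond to non-backtracking paths in $G$. So multicycles correspond bijectively to multigeodesics.

If $\S$ is closed, there is a pseudo-Anosov map $f$ whose singularities all have three prongs \cite{MS93}. Let $\mu$ be its attracting measured lamination, whose complement consists of $2|\chi|$ ideal triangles. Let $\tau_0$ be a trivalent train track obtained from a thin neighborhood of $\mu$. Its complementary regions are $2|\chi|$ triangles.

In both cases we use two standard facts \cite[Chapter 1]{PH92}. Distinct cycles are homotopic to distinct closed geodesics. Lifts of cycles to the universal cover are embedded lines, and any two of them meet in a connected set. For a spine, these are facts about trees. In the closed case they follow from an Euler characteristic count: in any cover, no union of the triangles is a disk with at most two cusps or an annulus with none.

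It follows that two lifts have linked endpoints exactly when they share a corridor and exchange sides along it. Therefore
\[
i(\gamma)=\cro_{\tau_0}(\gamma)\qquad\text{for every multicycle $\gamma$ on $\tau_0$.}
\]

\section{Constructing closed geodesics from multicurves}\label{sec:connect}

\subsection{A soft cutoff}
From now on, set
\[
t=\frac{\Lambda}{2K}\asymp K^{-1/2},\qquad q=e^{-t},\qquad F(k)=\min\{1,q^{2(k-K)}\}.
\]
The \textbf{mass} of a set of multigeodesics is the sum of $F(i(\gamma))$ over the set.

Meinardus's theorem \cite[Theorem 6.2]{And76} gives $p_r(k)\asymp k^{-(r+3)/4}e^{\pi\sqrt{2|\chi|k}}$ for $k\geq1$. The exponent is concave in $k$, with slope $t$ at $K$. Hence
\begin{equation}\label{eq:mass}
\sum_{k\leq K}p_r(k)\asymp\sum_kp_r(k)F(k)\asymp K^{1/4}Q(K).
\end{equation}
Since $\log Z(e^{-y})\leq r\pi^2/6y$ for $y>0$, we also have
\begin{equation}\label{eq:crude}
F(k)\leq q^{k-K},\qquad q^{-K}=e^{\Lambda/2},\qquad Z(q)\leq e^{\Lambda/2},\qquad Z(q^4)\leq e^{\Lambda/8}.
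\end{equation}

\subsection{Cutting and regluing}
Let $\gamma$ be a multicycle on any track, and let $o$ be a point inside a branch of weight $m\geq1$. Cutting $\gamma$ at $o$ leaves a multiset of $m$ arcs, together with the cycles that miss $o$. We call this the \textbf{cut data}.

Label the arcs. They have $m$ ends on the west side of $o$ and $m$ ends on the east side. If $a$ arcs have two west ends, then $a$ arcs have two east ends. A \textbf{gluing} $\omega$ is a matching of the west ends with the east ends, and its pairs are \textbf{joints}. A gluing closes the arcs up into loops, and so gives a multicycle $\gamma_\omega$ with the same weight as $\gamma$.

\begin{lem}\label{lem:uniform}
Each multicycle with the given cut data comes from the same number of gluings.
\end{lem}

\begin{proof}
Let $H$ be the group that permutes the labels of identical arcs. Consider the gluings that give $\sum m_\delta\delta$. Their $H$-orbits are indexed by a choice, for each $\delta$, of a partition $\lambda$ of $m_\delta$. It records how many times the various loops run around $\delta$. The stabilizer has order $\prod_\delta z_\lambda$, where $z_\lambda=\prod_j j^{k_j}k_j!$ if $\lambda$ has $k_j$ parts equal to $j$. The class equation of the symmetric group gives $\sum_\lambda1/z_\lambda=1$. So there are $|H|$ such gluings.
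\end{proof}

\begin{lem}\label{lem:swap}
Exchanging the east ends of two joints changes $\cro(\gamma_\omega)$ by at most $2m$.
\end{lem}

\begin{proof}
Crossings whose passages avoid both joints are unaffected. If one passage of a crossing runs through a given joint, then the other runs through a second joint at the same place in the corridor. These two joints determine the crossing. So at most $m$ crossings use a given joint, both before and after the exchange.
\end{proof}

\subsection{The probability of a single loop}
Fix cut data and an integer $k_0\geq0$. Choose $\omega$ with probability proportional to $F(k_0+\cro(\gamma_\omega))$. By Lemmas \ref{lem:split} and \ref{lem:uniform}, this describes how mass is distributed among the multicycles with given cut data on any track obtained by splitting $\tau_0$. Let $\Pi$ be the probability that the arcs form a single loop.

\begin{prop}\label{prop:loop}
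Fix $B\geq1$. The following hold with constants independent of the track, the cut data and $k_0$.
\begin{enumerate}
\item If $m\leq B\sqrt K$, then $\Pi\asymp\sqrt{a+1}/m$.
\item For every $m$, we have $\Pi\leq C\min\{m,\sqrt K\}^{-1/2}$.
\item If $m\leq B\sqrt K$ and at least $m/B$ arcs are marked, then with probability at least $c$ every loop contains a marked arc.
\end{enumerate}
\end{prop}

\begin{proof}
We reveal the joints one at a time, each time choosing a free west end and revealing its partner. If $j$ joints are unrevealed and no loop has closed, then the arcs have merged into $j$ longer arcs.

Suppose that exchanging two unrevealed joints changes $F$ by a factor of at most $R_j$. Then the conditional probabilities of the $j$ possible partners differ by a factor of at most $R_j$. So each of them lies in the interval
\begin{equation}\label{eq:interval}
\Big[\frac{1}{1+(j-1)R_j},\ \frac{R_j}{R_j+j-1}\Big].
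\end{equation}

\textbf{One step.} Let $u_a=\prod_{h=1}^a\frac{2h}{2h-1}\asymp\sqrt{a+1}$. Put $U=u_a/j$, where $a$ now counts the current arcs with two west ends. Put $U=0$ once a loop has closed. When $j=1$, the variable $U$ is the indicator of the event that we get a single loop.

Let $j\geq2$, and let $U'$ be the next value of $U\neq0$. We claim that its conditional expectation is
\[
\mathbb E\,U'=\frac{u_a}{j-1}(1-\theta)\qquad\text{for some $\theta$ in the interval \eqref{eq:interval}.}
\]
If the arc of the chosen end also has an east end, then one partner closes a loop and the others leave $a$ unchanged. Here $\theta$ is the probability of that partner. If the arc has two west ends, then $2a$ partners lower $a$ by one and the others leave it unchanged. Since $u_{a-1}=u_a(1-\frac1{2a})$, here $\theta$ is the average probability of those $2a$ partners. This proves the claim, and it follows that
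\begin{equation}\label{eq:step}
\Big(1+\frac{R_j-1}{j}\Big)^{-1}\leq\frac{\mathbb E\,U'}{U}\leq1+\frac{R_j-1}{j}.
\end{equation}

\textbf{The order of the steps.} We now choose the order so that we can take $R_j=e^{8tj}$. We work in stages. At the start of a stage, all $m'$ joints at the current cut point $o$ are unrevealed.

Delete the branches of weight zero. If $o$ is not on a circle and the west end of its branch is not a trunk, split the large branch $e_h$ found in Section \ref{sec:split}, and repeat. This process stops, because $D$ decreases. Each split branch misses $o$, so its matrix $x$ does not depend on the unrevealed joints. By Lemma \ref{lem:split}, we have only changed $\cro$ by a constant.

If $o$ is now on a circle, then all remaining gluings give the same multicycle, and we finish with $R_j=1$. Otherwise the west end of its branch is the trunk of a switch. Reveal the partners of the west ends that come from the lighter of the two other half-branches. During these steps $j\geq m'/2$. So by Lemma \ref{lem:swap} an exchange changes $\cro$ by at most $4j$, and it changes $F$ by a factor of at most $e^{8tj}$.

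Now slide $o$ onto the heavier half-branch. The joints at the new point are exactly the unrevealed ones, and the next stage begins.

\textbf{Proof of (1).} For $j\leq B\sqrt K$ we have $(R_j-1)/j\leq Ct$. Multiplying \eqref{eq:step} over all the steps shows that $\Pi$ is within a factor $e^{Ctm}\leq C$ of the initial value $u_a/m$.

\textbf{Proof of (2).} If $m\leq\sqrt K$, use (1). Otherwise run the stages until one starts with $m'\leq\sqrt K$. Then $m'\geq\sqrt K/2$, and we apply (1) conditionally. If we reach a circle before this happens, the conditional probability of a single loop is at most $1/m'\leq K^{-1/2}$.

\textbf{Proof of (3).} Here we use a different order, with $R_j=R=e^{4tm}\leq C$. Call a merged arc marked if it contains a marked arc. As long as some unmarked arc has a free west end, reveal the partner of that end. The number of marked arcs does not change, so $j-1\geq m/B$ at each step. By \eqref{eq:interval}, no loop closes during these steps with probability at least
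\[
\prod_j\frac{j-1}{j-1+R}\geq e^{-RB}.
\]
Afterwards all free west ends lie on marked arcs, so every loop will contain one.
\end{proof}

\subsection{Moving geodesics by mapping classes}
The factor $L^d$ in our lower bounds comes from the next lemma. Fix a closed geodesic $\beta_0$ that crosses every closed geodesic in the interior of $\S$. Its stabilizer in $\Mod$ is finite. Call a set $\A$ of closed geodesics \textbf{balanced} if
\[
i(\gamma,\beta)\asymp\sqrt K\,l(\beta)\qquad\text{for all }\gamma\in\A,\ \beta\in\Mod\cdot\beta_0.
\]

\begin{lem}\label{lem:mod}
If $\A$ is balanced, then each $\Mod$ orbit contains at most $C$ elements of $\A$. For each $R\geq1$, at least $cR^d\#\A$ geodesics $\gamma'\in\Mod\cdot\A$ satisfy $i(\gamma',\beta_0)\leq CR\sqrt K$.
\end{lem}

\begin{proof}
If $\gamma$ and $\psi\gamma$ both lie in $\A$, then
\[
\sqrt K\,l(\psi\beta_0)\leq C\,i(\psi\gamma,\psi\beta_0)=C\,i(\gamma,\beta_0)\leq C\sqrt K.
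\]
So $\psi$ lies in a fixed finite set. This proves the first claim, and it shows that the map $(\phi,\gamma)\mapsto\phi\gamma$ on $\Mod\times\A$ is at most $C$-to-one. By \eqref{eq:orbit}, at least $cR^d$ mapping classes $\phi$ have $l(\phi^{-1}\beta_0)\leq R\,l(\beta_0)$. For these, $i(\phi\gamma,\beta_0)=i(\gamma,\phi^{-1}\beta_0)\leq CR\sqrt K$.
\end{proof}

\section{Bounds for surfaces with boundary}\label{sec:boundary}

In this section $n\geq1$. We first sort multigeodesics by shear vector. We then show that each shear vector accounts for at most $CQ(K)$ closed geodesics with $i(\gamma)\leq K$, and that each small shear vector accounts for at least $cQ(K)$. Lemma \ref{lem:mod} finishes the proof.

\subsection{Shear vectors}\label{sec:shear}
Split all $r$ large branches of $\tau_0$ to get a track $\tau_1$. We call its $2r$ branches $e_{++}$ and $e_{--}$ the \textbf{diagonals}. The other branches form $n$ disjoint cycles, which are the boundary components of $\S$. So every other cycle uses a diagonal. Let $\partial_1,\dots,\partial_n$ be the weights of the boundary cycles, and let $\partial$ be their sum.

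The \textbf{shear vector} $s$ of a weight on $\tau_0$ has one coordinate for each edge $e$ of $G$:
\[
s_e=x_{++}-x_{--}=a_+-b_-=b_+-a_-.
\]
We write $|s|=\sum|s_e|$. Up to sign, the $s_e$ are the differences between the weights of consecutive corners along the boundary cycles. So two weights have the same shear vector exactly when they differ by an integer combination of the $\partial_p$.

An integer solution of the switch conditions is determined by its values on the $r$ edges, and any even values can occur. So the shear vectors form a lattice of rank $r-n=d$.

Each $s$ in this lattice comes from a unique weight $w_s$ that vanishes on some corner of each boundary cycle. Its entries are at most $C|s|$. A multigeodesic $\gamma$ with shear vector $s$ has weight $w_s+\sum j_p\partial_p$ with $j_p\geq0$. Put $j(\gamma)=\max_p j_p$. Length is comparable to total weight, so
\begin{equation}\label{eq:length}
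l(\gamma)\asymp|s(\gamma)|+j(\gamma).
\end{equation}

Let $\F_s$ be the set of multigeodesics in the interior of $\S$ with shear vector $s$. Let $\F_s^N$ be the subset where $j(\gamma)\leq N$. By adding boundary cycles, which creates no crossings, we identify $\F_s^N$ with the set of all multicycles of weight $w_s+N\partial$.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
All entries of $w_s+N\partial$ are at least $N$. By Corollary \ref{cor:count}, for every $N\geq k$ exactly $p_r(k)$ elements of $\F_s^N$ have $k$ self-intersections.
\end{proof}

This argument also shows that $j(\gamma)\leq i(\gamma)$ for all $\gamma\in\F_s$.

\subsection{The upper bound}

\begin{lem}\label{lem:upper}
Each $\F_s$ contains at most $CQ(K)$ closed geodesics with $i(\gamma)\leq K$.
\end{lem}

\begin{proof}
These geodesics lie in $\F_s^K$, which has mass at most $CK^{1/4}Q(K)$ by \eqref{eq:mass}. Fix a small $\eta>0$. For a diagonal $b$, group the multicycles with $w_b\geq\eta\sqrt K$ by their cut data at $b$. By Proposition \ref{prop:loop}(2), closed geodesics carry at most a fraction $CK^{-1/4}$ of the mass of each group. So they have total mass at most $CQ(K)$.

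It remains to count the multicycles whose diagonals all have weight less than $\eta\sqrt K$. They have at most $K^r$ different weights on $\tau_1$. Each of the $4r$ switches of $\tau_1$ meets a diagonal, and $\qb{a+b}{a}\leq1/(q)_a$. So by Theorem \ref{thm:product}, the number of these multicycles with $i(\gamma)\leq K$ is at most
\[
K^rq^{-K}(q)_{\lfloor\eta\sqrt K\rfloor}^{-2r}\leq K^r\exp\Big(\frac\Lambda2+\frac{2r}{t}\int_0^{t\eta\sqrt K}|\log(1-e^{-y})|\,dy\Big).
\]
For small $\eta$ this is at most $K^re^{3\Lambda/4}\leq CQ(K)$.
\end{proof}

By \eqref{eq:length}, geodesics of length at most $L$ have at most $CL^d$ different shear vectors. This proves Theorem \ref{thm:main}(1) when $n\geq1$.

\subsection{Typical multigeodesics}
In this subsection $|s|\leq\sqrt K$ and $N\geq\sqrt K$, and constants do not depend on $s$ or $N$. Call a subset of $\F_s^N$ \textbf{negligible} if its mass is at most $e^{\Lambda-c\sqrt K}$.

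\begin{lem}\label{lem:typical}
Fix a finite sequence of splittings of $\tau_0$. Outside a negligible set, every multicycle of weight $w_s+N\partial$ satisfies
\begin{equation}\label{eq:typical}
w_b\geq c\sqrt K\quad\text{and}\quad|w_b-N\partial_b|\leq C\sqrt K
\end{equation}
on every branch $b$ of the resulting track. Here $\partial_b$ is the total weight of the boundary cycles on $b$.
\end{lem}

\begin{proof}
Choose a multicycle with probability proportional to $q^{i(\gamma)}$. By \eqref{eq:crude}, it is enough to show that \eqref{eq:typical} fails with probability at most $e^{-c\sqrt K}$. It holds on $\tau_0$. We induct on the number of splittings, so condition on a weight that satisfies \eqref{eq:typical} and split once more.

A boundary cycle always turns $+$ when followed in one direction, and always turns $-$ in the other. So it has no passage of type $++$ or $--$. Hence $x_{++}-x_{--}=a_+-b_-=O(\sqrt K)$.

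By \eqref{eq:ratio}, the matrix $x$ has probability proportional to $q^{x_{++}x_{--}}/\prod(q)_{x_{\sigma\sigma'}}$. The matrix is determined by $x_{++}$, and raising $x_{++}$ by one multiplies its probability by
\[
\rho=q^{x_{++}+x_{--}+1}\,\frac{(1-q^{x_{+-}})(1-q^{x_{-+}})}{(1-q^{x_{++}+1})(1-q^{x_{--}+1})}.
\]
All row and column sums are at least $c\sqrt K$, and $t\asymp K^{-1/2}$. So for a small enough constant $\eta$ we have:
\begin{itemize}
\item $\rho\geq2$ if $\min\{x_{++},x_{--}\}\leq2\eta\sqrt K$;
\item $\rho\leq\frac12$ if $\min\{x_{+-},x_{-+}\}\leq2\eta\sqrt K$, or if $x_{++}\geq\sqrt K/\eta$.
\end{itemize}
Thus, except with probability $C2^{-\eta\sqrt K}$, all four entries are at least $\eta\sqrt K$ and $x_{++}\leq2\sqrt K/\eta$. This gives \eqref{eq:typical} on the new track, with new constants.
\end{proof}

Call a multigeodesic \textbf{regular} if every diagonal has weight between $c\sqrt K$ and $C\sqrt K$, where $c$ and $C$ are given by Lemma \ref{lem:typical} for $\tau_1$.

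\begin{lem}\label{lem:lower}
The regular closed geodesics in $\F_s^N$ have mass at least
\[
cK^{-1/4}\mass(\F_s^N)-e^{\Lambda-c\sqrt K}.
\]
\end{lem}

\begin{proof}
In a finite connected trivalent graph, any oriented edge can be joined to any other by a non-backtracking path. So in $\tau_1$ any oriented diagonal can be joined to any other by a route. By Lemmas \ref{lem:word} and \ref{lem:typical}, each fixed route occurs at least $c\sqrt K$ times in every multicycle outside a negligible set.

Number the diagonals $\Delta_1,\dots,\Delta_{2r}$. Let $E_h\subset\F_s^N$ consist of the multigeodesics whose components all meet $\Delta_1\cup\dots\cup\Delta_h$. Then $E_{2r}=\F_s^N$.

For $h\geq2$, cut at $\Delta_h$ and mark the arcs that meet $\Delta_1$. Some route goes from $\Delta_h$ to $\Delta_1$ without returning to $\Delta_h$. So outside a negligible set there are at most $C\sqrt K$ arcs, and at least $c\sqrt K$ of them are marked. These conditions depend only on the cut data, and so does membership in $E_h$. Proposition \ref{prop:loop}(3) gives
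\[
\mass(E_{h-1})\geq c\mass(E_h)-e^{\Lambda-c\sqrt K}.
\]

Now cut the elements of $E_1$ at $\Delta_1$. Some route passes through $\Delta_1$ in opposite directions on two consecutive visits. So outside a negligible set we have $a\geq c\sqrt K$ and $m\leq C\sqrt K$. By Proposition \ref{prop:loop}(1), the stated bound holds for the regular multigeodesics of the form $j\delta$, where $\delta$ is a closed geodesic.

Finally we discard those with $j\geq2$. They have $j\leq C\sqrt K$, $\delta\in\F_{s/j}$ and $i(j\delta)\geq4i(\delta)$. By Theorem \ref{thm:exact} and \eqref{eq:crude}, their mass is at most $C\sqrt K\,q^{-K}Z(q^4)\leq C\sqrt Ke^{5\Lambda/8}$, which is negligible.
\end{proof}

\subsection{Proof of Theorems \ref{thm:pants} and \ref{thm:main}(2)}
Take $N=K$ in Lemma \ref{lem:lower}. By \eqref{eq:mass}, for each $|s|\leq\sqrt K$ the regular closed geodesics in $\F_s$ have mass at least $cQ(K)$.

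For $k\geq K$ we have $Q(k)\leq Q(K)e^{t(k-K)}$ and $F(k)=e^{-2t(k-K)}$. Apply Lemma \ref{lem:upper} on intervals of length $\sqrt K$. We find that the closed geodesics in $\F_s$ with $i(\gamma)>K+A\sqrt K$ have mass at most $Ce^{-cA}Q(K)$. So for a large constant $A$, at least $cQ(K)$ regular ones have $i(\gamma)\leq K+A\sqrt K$.

Now sum over $s$, and replace $K$ by $\lfloor K-A\sqrt K\rfloor$. This changes $Q(K)$ by a bounded factor. We get a set $\A$ of closed geodesics, with all diagonal weights $\asymp\sqrt K$, such that
\begin{equation}\label{eq:family}
\#\A\geq cK^{d/2}Q(K)\quad\text{and}\quad i(\gamma)\leq K\text{ for all }\gamma\in\A.
\end{equation}

\textbf{The set $\A$ is balanced.} Let $z(\beta)\geq|s(\beta)|$ be the total weight of $\beta$ on the diagonals. Counting only the crossings whose corridor is an edge of $G$ gives
\begin{equation}\label{eq:zigzag}
i(\gamma,\beta)\geq\sum_e\big(w_{e_{++}}(\gamma)\,w_{e_{--}}(\beta)+w_{e_{--}}(\gamma)\,w_{e_{++}}(\beta)\big).
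\end{equation}
Choose $\beta_0$ to pass through every diagonal. Then $i(\gamma',\beta_0)\geq z(\gamma')\geq1$ for every interior closed geodesic $\gamma'$.

Let $\gamma\in\A$ and $\beta\in\Mod\cdot\beta_0$. Since $j(\beta)\leq i(\beta_0)$, \eqref{eq:length} gives $l(\beta)\leq Cz(\beta)$. So $i(\gamma,\beta)\geq c\sqrt K\,l(\beta)$ by \eqref{eq:zigzag}. For the reverse inequality, draw the boundary cycles of $\tau_1$ on $\partial\S$ and the diagonals as fixed geodesic arcs. The geodesic $\beta$ misses $\partial\S$ and meets each arc at most $Cl(\beta)$ times. So $i(\gamma,\beta)\leq C\sqrt K\,l(\beta)$.

\textbf{The range $L\geq C\sqrt K\log K$.} Fix a small $\eta>0$. Lemma \ref{lem:mod}, with $R$ a small multiple of $L/\sqrt K$, gives $cL^dQ(K)$ closed geodesics with $i(\gamma)\leq K$ and $|s(\gamma)|\leq\eta L$.

Let $N=\lceil A\sqrt K\log K\rceil$. By \eqref{eq:trunc} and \eqref{eq:crude}, for any $s$ the number of $\gamma\in\F_s$ with $i(\gamma)\leq K$ and $j(\gamma)>N$ is at most
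\[
q^{-K}\big(Z(q)-Z_{w_s+N\partial}(q)\big)\leq2re^\Lambda\frac{q^N}{1-q}.
\]
For a large constant $A$ this is $o(Q(K))$. So at least half of our geodesics have $j(\gamma)\leq N$. By \eqref{eq:length}, their length is at most $C(\eta L+N)\leq L$. This proves the first statement of Theorem \ref{thm:main}(2). Theorem \ref{thm:pants} is the case $d=0$, $r=3$.

\textbf{The range $L\geq C\sqrt K$.} Fix a small $\eta>0$, and take $s=0$ and $N=\lceil A\sqrt K\rceil$. By \eqref{eq:trunc} and \eqref{eq:mass},
\[
q^{-K}Z_{N\partial}(q)\geq\exp\big(\Lambda-Ce^{-cA}\sqrt K-C\log K\big).
\]
By strict concavity of the square root,
\[
\sum_{|k-K|>\eta K}p_r(k)q^{k-K}\leq e^{\Lambda-c\eta^2\sqrt K}.
\]
So for large $A$, most of $q^{-K}Z_{N\partial}(q)$ comes from terms with $|k-K|\leq\eta K$. For these terms $F(k)\geq q^{k-K}e^{-\eta\Lambda/2}$, and hence $\mass(\F_0^N)\geq e^{(1-\eta)\Lambda}$.

By Lemma \ref{lem:lower}, the closed geodesics in $\F_0^N$ have mass at least $e^{(1-2\eta)\Lambda}$. By \eqref{eq:crude}, those with $i(\gamma)>(1+6\eta)K$ have mass at most $e^\Lambda q^{6\eta K}=e^{(1-3\eta)\Lambda}$. Therefore
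\[
\#\G^c\big(CA\sqrt K,(1+6\eta)K\big)\geq\tfrac12e^{(1-2\eta)\Lambda}.
\]
As $\eta$ is arbitrarily small, this proves the second statement. \qed

\begin{rem}\label{rem:range}
Suppose $L\leq c\sqrt K\log K$ with $c$ small. Geodesics of length at most $L$ have weights $w$ with entries at most $N$, where $N\asymp L$. In the proof of Corollary \ref{cor:count} we then have $r_j=0$ for $j>N$. So
\[
Z_w(q)\leq Z(q)\prod_{j>N}(1-q^j)^r\leq Z(q)e^{-K^{1/4}}.
\]
Summing over $w$ gives $\#\G^c(L,K)\leq K^Ce^{\Lambda-K^{1/4}}=o(Q(K))$. Thus the factor $\log K$ in the threshold is needed.
\end{rem}

\section{Bounds for closed surfaces}\label{sec:closed}

\subsection{The upper bound}
Let $\S$ be closed, and let $f$, $\mu$ and $\tau_0$ be as in Section \ref{sec:tracks}. By Corollary \ref{cor:count}, each weight $w$ on $\tau_0$ carries exactly one simple multigeodesic $\alpha_w$.

\begin{lem}\label{lem:shortest}
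In every hyperbolic metric on $\S$, the shortest multigeodesic of weight $w$ is $\alpha_w$.
\end{lem}

\begin{proof}
It is enough to shorten a multicycle that has a crossing. Cut the two passages at a point of the corridor and reconnect them the other way. This preserves the weight. The corresponding lifted geodesics cross at one point, and the same surgery there gives broken geodesics of the same total length. Straightening them reduces the length. So we only need to check that the two surgeries have homotopic results.

This is clear if the passages lie on different cycles, or on different copies of one cycle. Otherwise the two lifts are $\xi$ and $h\xi$, where $\xi:\mathbb R\to\tilde\S\cong\mathbb R^2$ satisfies $\xi(y+1)=h_0\xi(y)$, and the deck transformation $h$ is not a power of $h_0$. Consider the zeros of
\[
(y,y')\mapsto\xi(y)-h\xi(y')
\]
while the cycle is homotoped to its geodesic. They stay in a compact set. They never meet the lines $y-y'\in\mathbb Z$, because the deck group acts freely. So the degree on each strip between these lines is constant.

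For the geodesic there is a single zero, of degree $\pm1$. For the cycle the zero set is connected, so it lies in the same strip. The strip determines the homotopy classes of the two loops into which the double point divides the curve. These determine the result of the surgery.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) for closed surfaces]
For each closed geodesic $\gamma$ we have $i(f^h\gamma,\mu)\to0$ and $l(f^h\gamma)\to\infty$ as $h\to\infty$. So a complete geodesic that is a limit of the $f^h\gamma$ cannot cross $\mu$. Since the complement of $\mu$ consists of ideal triangles, it is a leaf of $\mu$. Hence, for large $h$, the geodesic $f^h\gamma$ is $C^1$-close to $\mu$ and is carried by $\tau_0$, with some weight at least $\sqrt K$.

Choose one $h$ that works for all of the finitely many $\gamma\in\G^c(L,K)$. Let $w$ be the weight of some $f^h\gamma$. Lemma \ref{lem:shortest}, applied to the metric $f^h_*X$, gives $l(f^{-h}\alpha_w)\leq L$. There are at most $CL^d$ simple multigeodesics of length at most $L$ \cite{Mir08}. So at most $CL^d$ weights occur.

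For each of these weights, the multicycles have mass at most $CK^{1/4}Q(K)$, by Corollary \ref{cor:count} and \eqref{eq:mass}. Cut at a heaviest branch. By Proposition \ref{prop:loop}(2), the closed geodesics have mass at most $CQ(K)$.
\end{proof}

\begin{rem}\label{rem:multi}
Without the last step, the same argument shows that at most $CL^dK^{1/4}Q(K)$ multigeodesics have length at most $L$ and at most $K$ self-intersections. For interior multigeodesics on a surface with boundary, this follows from Theorem \ref{thm:exact} and \eqref{eq:length}.
\end{rem}

\subsection{The lower bound}
We use geodesic currents \cite{Bon88}. The intersection form extends continuously to them, and the currents of length one form a compact set. Each point $Y$ of Teichm\"uller space has a Liouville current $\lambda_Y$, with $i(\lambda_Y,\cdot)=l_Y$ and $i(\lambda_Y,\lambda_Y)=\pi^2|\chi|$. Set
\[
I(Y,Y')=\frac{i(\lambda_Y,\lambda_{Y'})}{\pi^2|\chi|}.
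\]
This function is smooth \cite{BCLS15}. It takes its minimum value $1$ on the diagonal, and the Hessian of $I(X,\cdot)$ at $X$ is a positive multiple of the Weil--Petersson metric \cite{Wol86,Bon88}.

Fix $Y$, and choose $\gamma$ uniformly among the $(1+o(1))e^T/2T$ closed geodesics with $l_Y(\gamma)\leq T$. We need three known facts about the limit $T\to\infty$.
\begin{itemize}
\item[(a)] The current $\gamma/T$ tends in probability to $\lambda_Y/\pi^2|\chi|$ \cite{Lal87}.
\item[(b)] For some constant $\kappa$, the variable $(i(\gamma)-\kappa T^2)/T$ converges in distribution \cite[Theorem 1.3]{Lal14}. By (a), $\kappa=1/(2\pi^2|\chi|)$, so $\kappa\Lambda^2=K$.
\item[(c)] For each $Y'$, the variables $(l_{Y'}(\gamma)-T\,I(Y,Y'))/\sqrt T$ are tight. Indeed, $l_{Y'}(\gamma)$ is the integral over $\gamma$ of a H\"older function on the unit tangent bundle of $Y$ \cite{BCLS15}, whose Liouville average is $I(Y,Y')$ by (a). So the central limit theorem for periodic orbits \cite{Lal87,CS21} applies.
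\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Suppose first that $L\leq\Lambda$. Take $Y=X$ and $T=L-A$. Then $\kappa T^2\leq K-2\kappa AT$. So by (b), for a large constant $A$, at least half of the closed geodesics of length at most $T$ have $i(\gamma)\leq K$. Huber's theorem now gives both bounds.

Next we construct a balanced set $\A\subset\G^c((1+\epsilon)\Lambda,K)$ that satisfies \eqref{eq:family}. The derivative of $I$ in its first variable vanishes on the diagonal. Differentiating this identity shows that the mixed Hessian of $I$ at $(X,X)$ is minus the Hessian of $I(\cdot,X)$, so it is non-degenerate. Hence there are points $Y_1,\dots,Y_d$ for which the map
\[
Y\mapsto\big(I(Y,Y_1),\dots,I(Y,Y_d)\big)
\]
is bi-Lipschitz on a small coordinate ball $V$ around $X$. We take $V$ so small that $l\leq(1+\epsilon)l_Y$ for all $Y\in V$.

For a positive integer $A$, put $T=\Lambda-A$. Let $\A_Y$ be the set of closed geodesics $\gamma$ such that $l_Y(\gamma)\leq T$, $i(\gamma)\leq K$, and
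\[
|l_{Y_h}(\gamma)-T\,I(Y,Y_h)|\leq A\sqrt T,\qquad\frac12\leq\frac{\pi^2|\chi|\,i(\gamma,\beta)}{T\,l_Y(\beta)}\leq2
\]
for all $h\leq d$ and all closed geodesics $\beta$. By compactness, the last condition holds whenever $\gamma/T$ is close to $\lambda_Y/\pi^2|\chi|$. So by (a), (b) and (c), each $Y\in V$ has an $A$ for which
\[
\liminf_{K\to\infty}\,Te^{-T}\#\A_Y\geq\tfrac14.
\]
A single $A$ works for a set of $Y$ of positive volume, and we fix such an $A$. By Fatou's lemma,
\[
\int_V\#\A_Y\,dY\geq ce^T/T
\]
for all large $K$.

If $\gamma\in\A_Y\cap\A_{Y'}$, then $Y$ and $Y'$ are within distance $C/\sqrt T$. So each $\gamma$ contributes at most $CT^{-d/2}$ to the integral. Since $r=d$, the set $\A=\bigcup_{Y\in V}\A_Y$ therefore satisfies
\[
\#\A\geq cT^{d/2-1}e^T\asymp K^{d/2}Q(K).
\]
It is balanced, and it lies in $\G^c((1+\epsilon)\Lambda,K)$.

This gives the lower bound for $(1+\epsilon)\Lambda\leq L\leq C\sqrt K$. For larger $L$, note that $l(\gamma')\leq C\,i(\gamma',\beta_0)$ for all $\gamma'$, because $\beta_0$ fills $\S$. So Lemma \ref{lem:mod} with $R=cL/\sqrt K$ gives the lower bound. The upper bound is part (1).
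\end{proof}

\section{Counting orbits}

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
On every surface we have constructed a balanced set that satisfies \eqref{eq:family}. By Lemma \ref{lem:mod}, it meets at least $cK^{d/2}Q(K)$ orbits.

For the upper bound, draw a non-simple curve with at most $K$ double points, and collapse a maximal tree in its image. The curve becomes a product of at most $2K$ simple loops that meet only at the base point. If we discard trivial loops and identify homotopic ones, we get one of finitely many systems of loops, up to homeomorphism. There are also only finitely many orbits of simple curves. So every orbit meets $\G^c(CK,K)$, and by Theorem \ref{thm:main}(1) there are at most $CK^dQ(K)$ orbits.
\end{proof}

\end{document}
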